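\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\fo}{\mathfrak{o}}\newcommand{\fO}{\mathfrak{O}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\trd}{trd}\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
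\numberwithin{equation}{section}

\title[Free actions by rational rotations]{Virtually special groups acting freely on spheres by rational rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Free groups act freely on spheres by rotations with rational entries. We show that the same is true of every finitely generated torsion-free virtually special group, and so of the fundamental group of every closed hyperbolic $3$-manifold. The entries can be taken in $\bZ[1/p]$ for any prime $p$, which places these groups inside cocompact lattices of $p$-adic Lie groups. We also prove that a given right-angled Artin group embeds in every central division algebra over a global field whose degree has enough distinct prime divisors, and that a condition of this kind is necessary. In positive characteristic, this gives embeddings of all right-angled Artin groups in Cartwright--Steger lattices which are isometric up to scale.
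\end{abstract}

\maketitle

\section{Introduction}

The Hausdorff--Banach--Tarski paradox rests on the existence of a free group of rotations. Such a group can be written down with rational matrices, and \'Swierczkowski \cite{Sw} introduced a short way of checking freeness: one clears denominators and shows that a reduced word does not vanish modulo a prime. Dekker \cite{De} and Deligne--Sullivan \cite{DS} show that a free group of rank two acts \emph{freely} by rotations on every odd-dimensional sphere of dimension at least three. Deligne and Sullivan place the group in a division algebra, where $g-1$ is invertible for every $g\neq 1$. Sat\^o \cite{Sa} obtains free actions by rational rotations on the spheres $S^{4n-1}$.

Which other infinite groups are groups of rational rotations, and which of them can act freely? The question is arithmetic. A finitely generated subgroup of $\SO_N(\bQ)$ lies in $\SO_N(\bZ[1/m])$ for some $m$. Since $\SO_N(\bR)$ is compact, it is discrete in
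\[
   \prod_{p\mid m}\SO_N(\bQ_p),
\]
and it acts properly on a product of Bruhat--Tits buildings. The natural test cases are the fundamental groups of closed hyperbolic manifolds.

Agol \cite{Ag2} observes that right-angled Artin groups, and hence hyperbolic $3$-manifold groups, embed in compact Lie groups. His representations are Galois conjugates of reflection representations, and they are faithful because they are discrete at a second real place. Over $\bQ$ there is no such place, and discrete groups over non-archimedean fields have been hard to find. Fisher, Larsen, Spatzier, and Stover \cite{FLSS} study this problem for surface groups and products of trees. Douba, Kubrak, and Tsouvalas \cite{DKT} find undistorted copies of $\bZ^2*\bZ$ in lattices of $\SL_3$ over non-archimedean local fields, and a recent preprint of Tsouvalas \cite{Ts} concerns non-archimedean discrete groups and doubles of free groups. These are the closest earlier works known to us.

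Call a group \emph{virtually special} if it has a subgroup of finite index which embeds in a right-angled Artin group. We answer both questions for this class.

\begin{thmABC}\label{thm:A}
Let $G$ be a finitely generated virtually special group, and let $p$ be a prime. Then there are an integer $N$ and an injective homomorphism
\[
   \sigma:G\longrightarrow \SO_N(\bZ[1/p])
\]
such that $1$ is not an eigenvalue of $\sigma(g)$ for any $g\in G$ of infinite order. In particular, if $G$ is torsion-free, then it acts freely on $S^{N-1}$. If a finite index subgroup of $G$ is an undistorted subgroup of a right-angled Artin group, then $\sigma$ can be chosen with undistorted image.
\end{thmABC}

By theorems of Agol \cite{Ag1} and Haglund--Wise \cite{HW}, the last hypothesis holds for every hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. By Kahn--Markovi\'c \cite{KM} and Bergeron--Wise \cite{BW}, these include the groups of closed hyperbolic $3$-manifolds.

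\begin{cor}
Let $M$ be a closed hyperbolic $3$-manifold, and let $p$ be a prime. Then, for some $N$, the group $\pi_1(M)$ is an undistorted subgroup of the cocompact lattice $\SO_N(\bZ[1/p])\leq \SO_N(\bQ_p)$ which acts freely on $S^{N-1}$.
\end{cor}

As in the work of Deligne and Sullivan, the action is free because it comes from a division algebra. Our second result says which division algebras can be used. Write $\omega(d)$ for the number of distinct prime divisors of $d$.

\begin{thmABC}\label{thm:B}
Let $D$ be a central division algebra of degree $d$ over a global field.
\begin{enumerate}
\item If $\omega(d)\geq r(r+1)/2+2$, then every right-angled Artin group on $r$ generators embeds in $D^\times$.
\item If the direct product of $m$ free groups of rank two embeds in $D^\times$, then $\omega(d)\geq m$.
\end{enumerate}
\end{thmABC}

Thus a family of such algebras contains all right-angled Artin groups if and only if $\omega(d)$ is unbounded on the family.

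Over a function field, division algebras give cocompact lattices in $\PGL_d$. Among them are the groups of Cartwright and Steger \cite{CS}, which act simply transitively on the vertices of the building of $\PGL_d(\bF_q((y)))$ and underlie the explicit Ramanujan complexes of Lubotzky, Samuels, and Vishne \cite{LSV}. Here our embeddings have an exact metric description.

\begin{thmABC}\label{thm:C}
Let $D$ be a central division algebra of degree $d$ over a global function field $K$, split at a place $v$, and let $\Gamma\leq\PGL_d(K_v)$ be an arithmetic lattice derived from $D$. Let $A$ be a right-angled Artin group on $r$ generators, and suppose that $\omega(d)\geq r(r+1)/2+2$. Then there are a homomorphism $\rho:A\to\Gamma$, a vertex $x_0$ of the building of $\PGL_d(K_v)$, and an integer $\ell\geq1$ such that
\[
   \dist(x_0,\rho(w)x_0)=2\ell\,|w|\qquad\text{for all } w\in A .
\]
In particular, for every prime power $q$, every right-angled Artin group embeds in a Cartwright--Steger group over $\bF_q$.
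\end{thmABC}

All three theorems come from one construction. We take a tensor product with one factor for each pair of non-commuting generators, and let each generator act only on the factors in which it appears. The commutation relations then hold automatically. This way of arranging the generators is used for random matrices by Charlesworth--Collins \cite{CC} and Magee--Thomas \cite{MT}. Our contribution is a congruence condition, which we call \emph{admissibility}, that makes such a representation faithful. After denominators are cleared, admissible generators reduce to the transition matrices of a finite automaton accepting the geodesic words, so \'Swierczkowski's argument applies. That such automata exist is well known; see \cite{LMW}. Admissibility is an open condition on each generator separately, and so each generator can be found in its own arithmetic lattice.

The dimensions we obtain are large, and we make no claim about small ones. In particular, we do not decide whether $\SO_3(\bQ)$ contains a closed hyperbolic surface group.

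Section~\ref{sec:prelim} recalls the facts we need about buildings, division algebras, and arithmetic groups. Section~\ref{sec:admissible} introduces admissible elements and proves the embedding criterion. Section~\ref{sec:division} proves Theorems~\ref{thm:B} and~\ref{thm:C}, and Section~\ref{sec:rotations} proves Theorem~\ref{thm:A}.

A small example shows the whole mechanism. Let
\[
   A=\langle a,b,c\mid ab=ba\rangle\cong\bZ^2*\bZ .
\]
The non-commuting pairs are $\{a,c\}$ and $\{b,c\}$. We attach to them division algebras $D_1$ and $D_2$ of degrees $5$ and $7$, and we send $a$ into $D_1$, $b$ into $D_2$, and $c$ into $D_1\otimes D_2$. After reduction, each factor records which letter of its pair was applied last. Reading from right to left and starting from a blank state, the words $a^{-1}ca$ and $a^{-1}ba$ give
\[
  (*,*)\mapsto(a,*)\mapsto(c,c)\mapsto(a^{-1},c),
  \qquad
  (*,*)\mapsto(a,*)\mapsto(a,b)\mapsto 0 .
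\]
The geodesic word survives and the other does not. The result is a free action of $A$ by rational rotations on the unit sphere of $\bR^{N}$, where $N=8\cdot35^2$.

\begin{nota}
The following conventions are in force.
\begin{enumerate}
\item Graphs are finite and have no loops or multiple edges.
\item Algebras are finite-dimensional. The reduced norm and reduced trace are $\Nrd$ and $\trd$.
\item For a nonzero matrix $g$ over a discretely valued field, $\nu(g)$ is the least valuation of an entry of $g$. Thus $\nu(gh)\geq\nu(g)+\nu(h)$.
\item A finitely generated subgroup of a finitely generated group is \emph{undistorted} if its inclusion is a quasi-isometric embedding.
\end{enumerate}
\end{nota}

\section{Algebraic preliminaries}\label{sec:prelim}

\subsection{Right-angled Artin groups}\label{sec:raag}

Let $\Lambda$ be a graph with vertex set $S$. Its \emph{right-angled Artin group} is
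\[
   A_\Lambda=\langle S\mid st=ts\text{ whenever $s$ and $t$ are adjacent}\rangle .
\]
A \emph{letter} is a symbol $s^{\pm1}$ with $s\in S$, and $s$ is the \emph{vertex} of this letter. We write $|w|$ for the word length of $w\in A_\Lambda$, and call a word \emph{geodesic} if no shorter word represents the same element.

Let $\cN$ be the set of \emph{non-edges}, that is, of pairs $\{s,t\}$ of distinct non-adjacent vertices, and put
\[
   \cN(s)=\{e\in\cN: s\in e\}.
\]
Adding an isolated vertex to $\Lambda$ replaces $A_\Lambda$ by $A_\Lambda*\bZ$ and does not change the word length of the elements of $A_\Lambda$. We therefore assume from now on that
\begin{equation}\label{eq:nonempty}
   \cN(s)\neq\varnothing\qquad\text{for all }s\in S .
\end{equation}
If the original graph has $r$ vertices, then after this change $\#\cN\leq r(r+1)/2$.

\subsection{The building}

Let $k$ be a non-archimedean local field with valuation ring $\fo$ and uniformizer $\varpi$, normalized to have valuation $1$. The vertices of the Bruhat--Tits building of $\PGL_n(k)$ are the homothety classes of $\fo$-lattices in $k^n$. Two distinct classes are adjacent if they have representatives with $\varpi L\subset L'\subset L$. We write $\dist$ for the graph distance.

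Let $x_0=[\fo^n]$. If $g\in\GL_n(k)$ has elementary divisors $\varpi^{a_1},\dots,\varpi^{a_n}$ with $a_1\leq\dots\leq a_n$, then $\dist(x_0,gx_0)=a_n-a_1$. Equivalently,
\begin{equation}\label{eq:distance}
   \dist(x_0,gx_0)=-\nu(g)-\nu(g^{-1}).
\end{equation}

\subsection{Division algebras}

We use the following classical facts; see \cite[Chapters 14 and 18]{Pi} and, for function fields, \cite[Section 32]{Re}.

\begin{prop}\label{prop:brauer}
Let $K$ be a field.
\begin{enumerate}
\item A tensor product of central division $K$-algebras of pairwise coprime degrees is a division algebra.
\item Let $D$ be a central division $K$-algebra of degree $d_1\cdots d_m$, where the $d_i$ are pairwise coprime. Then $D\cong D_1\otimes\dots\otimes D_m$ with $D_i$ a central division algebra of degree $d_i$. Every field which splits $D$ splits each $D_i$.
\item If $K$ is a global field, then the degree of a central division $K$-algebra equals its order in the Brauer group, and the algebra splits at all but finitely many places.
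\end{enumerate}
\end{prop}

We also need the following case of Albert's classification of positive involutions.

\begin{prop}[{\cite[Section 21, Theorem 2]{Mu}}]\label{prop:albert}
Let $E\subset\bC$ be an imaginary quadratic field, and let $D$ be a central division $E$-algebra. Suppose that the local invariant of $D$ vanishes at every finite place fixed by complex conjugation, and that the invariants at any two conjugate places have sum zero. Then $D$ has an involution $x\mapsto x^*$ extending complex conjugation on $E$, and there is an isomorphism $D\otimes_E\bC\cong M_n(\bC)$ under which it becomes the conjugate transpose.
\end{prop}

\subsection{Arithmetic lattices}

Let $K$ be either $\bQ$ or a global function field, let $v$ be a non-archimedean place, and let $R\subset K$ be the ring of elements integral at all non-archimedean places other than $v$. The next statement is a case of the reduction theory of Borel, Harish-Chandra, Behr, and Harder.

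\begin{thm}[{\cite[Theorem I.3.2.4]{Ma}}]\label{thm:lattice}
Let $\mathbf H\leq\GL_n$ be a connected semisimple group which is defined and anisotropic over $K$. If $K=\bQ$, assume that $\mathbf H(\bR)$ is compact. Then $\mathbf H(K)\cap\GL_n(R)$ is a cocompact lattice in $\mathbf H(K_v)$. Its commensurability class does not depend on the embedding in $\GL_n$.
\end{thm}

Suppose that $K$ is a function field, that $D$ is a central division $K$-algebra of degree $d$ split at $v$, and that $\fO\subset D$ is an $R$-order. By Theorem~\ref{thm:lattice}, the elements of $\fO$ of reduced norm one form a cocompact lattice in $\SL_d(K_v)$. An \emph{arithmetic lattice derived from $D$} is a subgroup of $\PGL_d(K_v)$ commensurable with the image of $\fO^\times$.

For every $d\geq2$ and every prime power $q$, the Cartwright--Steger group in $\PGL_d(\bF_q((y)))$ is a lattice of this kind. It is derived from the cyclic division algebra generated over $\bF_q(y)$ by $\bF_{q^d}$ and an element $z$ with
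\[
   z\xi=\xi^qz\quad(\xi\in\bF_{q^d}),\qquad z^d=1+y;
\]
see \cite{CS} and \cite[Sections 3 and 4]{LSV}.

\section{Admissible elements}\label{sec:admissible}

In this section we fix a graph $\Lambda$ satisfying \eqref{eq:nonempty}, a non-archimedean local field $k$, and an integer $n_e\geq5$ for each $e\in\cN$.

\subsection{An automaton on a tensor product}

For $e=\{s,t\}\in\cN$, choose a set $B_e$ of $n_e$ symbols containing
\[
   *,\quad s,\quad s^{-1},\quad t,\quad t^{-1},
\]
and let $V_e$ be the $k$-vector space with basis $B_e$. Put
\[
   V=\bigotimes_{e\in\cN}V_e,\qquad W_s=\bigotimes_{e\in\cN(s)}V_e .
\]
These spaces have bases consisting of tuples of symbols, and all matrices are taken in these bases. We regard $\End(W_s)$ as a subalgebra of $\End(V)$ by letting it act as the identity on the remaining factors. If $s$ and $t$ are adjacent, then $\cN(s)\cap\cN(t)=\varnothing$. Hence
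\begin{equation}\label{eq:commute}
   \End(W_s)\text{ and }\End(W_t)\text{ commute whenever $s$ and $t$ are adjacent.}
\end{equation}

Let $x$ be a letter with vertex $s$, and let $u_x=(x,\dots,x)$ be the corresponding basis vector of $W_s$. By \eqref{eq:nonempty}, we have $u_x\neq u_{x^{-1}}$. Define $P_x\in\End(W_s)$ on basis vectors $b$ by
\[
   P_x\,b=\begin{cases}0&\text{if } b=u_{x^{-1}},\\ u_x&\text{otherwise.}\end{cases}
\]
The matrix $P_x$ has rank one and entries in $\{0,1\}$, and
\begin{equation}\label{eq:idempotent}
   P_x^2=P_x,\qquad P_xP_{x^{-1}}=0 .
\end{equation}
As an operator on $V$, it sends each basis vector either to a basis vector or to zero.

\begin{lem}\label{lem:automaton}
Let $b_0=(*,\dots,*)\in V$. If $x_m\cdots x_1$ is a geodesic word in $A_\Lambda$, then $P_{x_m}\cdots P_{x_1}b_0$ is a basis vector of $V$.
\end{lem}

\begin{proof}
We show by induction on $j$ that $b_j=P_{x_j}\cdots P_{x_1}b_0$ is the following basis vector. Its $e$-coordinate is $x_i$, where $i\leq j$ is the largest index such that the vertex of $x_i$ lies in $e$, and it is $*$ if there is no such index. This holds for $j=0$.

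Assume it for $j-1$, and let $s$ be the vertex of $x_j$. The operator $P_{x_j}$ replaces the coordinates of $b_{j-1}$ indexed by $\cN(s)$ with $x_j$ and leaves the others alone, as required, unless all of these coordinates are equal to $x_j^{-1}$.

Suppose that they are. Since $\cN(s)$ is non-empty, some earlier letter has vertex $s$; let $x_i$ be the last one. For each $t\neq s$ not adjacent to $s$, the $\{s,t\}$-coordinate of $b_{j-1}$ shows that $x_i=x_j^{-1}$ and that none of $x_{i+1},\dots,x_{j-1}$ has vertex $t$. So all of these intermediate letters commute with $s$. Deleting $x_i$ and $x_j$ then gives a shorter word for the same element, which is a contradiction.
\end{proof}

\subsection{The embedding criterion}

Let $s\in S$ and $\ell\geq1$. We call $g\in\GL(W_s)$ \emph{$\ell$-admissible} for $s$ if $\varpi^\ell g$ and $\varpi^\ell g^{-1}$ have entries in $\fo$ and
\[
   \varpi^\ell g\equiv P_s,\qquad \varpi^\ell g^{-1}\equiv P_{s^{-1}}\pmod{\varpi}.
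\]
These conditions define an open subset of $\GL(W_s)$.

\begin{prop}\label{prop:criterion}
Suppose that $g_s\in\GL(W_s)$ is $\ell$-admissible for each $s\in S$. Then $s\mapsto g_s$ extends to a homomorphism $\rho:A_\Lambda\to\GL(V)$, and
\[
   \nu(\rho(w))=-\ell\,|w|,\qquad \dist(x_0,\rho(w)x_0)=2\ell\,|w|
\]
for all $w\in A_\Lambda$, where $x_0$ is the class of the lattice spanned by the basis of $V$. In particular, the induced map $A_\Lambda\to\PGL(V)$ is injective.
\end{prop}

\begin{proof}
The homomorphism exists by \eqref{eq:commute}. Write $w=x_m\cdots x_1$ with $m=|w|$. Then
\[
   \varpi^{\ell m}\rho(w)=\bigl(\varpi^\ell\rho(x_m)\bigr)\cdots\bigl(\varpi^\ell\rho(x_1)\bigr)
\]
has entries in $\fo$ and is congruent to $P_{x_m}\cdots P_{x_1}$ modulo $\varpi$. By Lemma~\ref{lem:automaton}, the latter matrix has an entry equal to $1$. Hence $\nu(\varpi^{\ell m}\rho(w))=0$, which is the first formula. The second follows by applying the first to $w$ and $w^{-1}$ and using \eqref{eq:distance}.
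\end{proof}

\subsection{Admissible elements in lattices}

For $s\in S$, set
\[
   a_s=\varpi^{-1}P_s+\varpi P_{s^{-1}}+(1-P_s-P_{s^{-1}}).
\]
By \eqref{eq:idempotent}, the matrices $P_s$ and $P_{s^{-1}}$ are orthogonal idempotents of rank one. Therefore $a_s\in\SL(W_s)$, and for all $j\in\bZ$,
\[
   a_s^{\,j}=\varpi^{-j}P_s+\varpi^{j}P_{s^{-1}}+(1-P_s-P_{s^{-1}}).
\]
In particular, $a_s^\ell$ is $\ell$-admissible for every $\ell\geq1$.

The next lemma is the recurrence argument known as Selberg's property (S).

\begin{lem}\label{lem:recurrence}
Every lattice $\Gamma_s\leq\SL(W_s)$ contains an $\ell$-admissible element for some $\ell\geq1$.
\end{lem}

\begin{proof}
Let $U\leq\SL(W_s)$ be the open subgroup of matrices with entries in $\fo$ which are congruent to $1$ modulo $\varpi$. The space $\Gamma_s\backslash\SL(W_s)$ carries a finite invariant measure, and the image $\Omega$ of $U$ has positive measure. So the sets $\Omega a_s^j$, for $j\geq0$, are not pairwise disjoint, and $\Omega a_s^\ell$ meets $\Omega$ for some $\ell\geq1$. This gives $u,u'\in U$ with $g=ua_s^\ell u'\in\Gamma_s$. Since $u$ and $u'$ and their inverses are integral and congruent to $1$, the element $g$ is $\ell$-admissible along with $a_s^\ell$.
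\end{proof}

\begin{prop}\label{prop:lattices}
For each $s\in S$, let $\Gamma_s\leq\SL(W_s)$ be a lattice. Then there are an integer $\ell\geq1$ and $\ell$-admissible elements $g_s\in\Gamma_s$ for all $s\in S$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:recurrence} gives an $\ell_s$-admissible element $h_s\in\Gamma_s$ for each $s$. Since $P_s$ and $P_{s^{-1}}$ are idempotent, $h_s^j$ is $j\ell_s$-admissible for all $j\geq1$. Take $\ell$ to be a common multiple of the $\ell_s$, and put $g_s=h_s^{\ell/\ell_s}$.
\end{proof}

\section{Subgroups of division algebras}\label{sec:division}

\subsection{Splitting the algebra along the graph}\label{sec:splitting}

Let $D$ be a central division algebra of degree $d$ over a global field $K$, with $\omega(d)\geq r(r+1)/2+2$. Start with a graph on $r$ vertices and enlarge it as in Section~\ref{sec:raag}. Then $d$ has at least $\#\cN$ prime divisors greater than $3$, so we can write
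\[
   d=\prod_{e\in\cN}n_e
\]
with the $n_e$ pairwise coprime and at least $5$. Proposition~\ref{prop:brauer} gives a decomposition $D=\bigotimes_{e\in\cN}D_e$ with $D_e$ of degree $n_e$. For $s\in S$, put
\[
   D_s=\bigotimes_{e\in\cN(s)}D_e\subseteq D .
\]

Let $v$ be a non-archimedean place which splits $D$, and take $k=K_v$. Choose isomorphisms $D_e\otimes_Kk\cong\End(V_e)$. Their tensor products give compatible identifications
\begin{equation}\label{eq:identify}
   D\otimes_Kk=\End(V),\qquad D_s\otimes_Kk=\End(W_s).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}(1)]
A place $v$ as above exists by Proposition~\ref{prop:brauer}. The $1$-admissible elements for $s$ form an open subset of $\End(W_s)$ containing $a_s$. Since $K$ is dense in $k$, the algebra $D_s$ is dense in $\End(W_s)$, so it contains a $1$-admissible element $g_s$. By Proposition~\ref{prop:criterion}, the $g_s$ generate a copy of $A_\Lambda$ in $D^\times$.
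\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Any two isomorphisms $D\otimes_KK_v\cong M_d(K_v)$ differ by a conjugation, so we may use the one in \eqref{eq:identify}. Let $\fO\subset D$ be an $R$-order such that $\Gamma$ is commensurable with the image of $\fO^\times$. For each $s$, the ring $\fO\cap D_s$ is an $R$-order in the division algebra $D_s$. Its elements of reduced norm one form a lattice in $\SL(W_s)$ by Theorem~\ref{thm:lattice}. Those whose image in $\PGL(V)$ lies in $\Gamma$ form a subgroup $\Gamma_s$ of finite index, which is again a lattice. The theorem now follows from Propositions~\ref{prop:lattices} and~\ref{prop:criterion}.
\end{proof}

\subsection{An obstruction}

Theorem~\ref{thm:B}(2) is a special case of the following.

\begin{prop}\label{prop:obstruction}
Let $D$ be a central division algebra of degree $d$ over a global field $K$. If $D^\times$ contains non-abelian subgroups $H_1,\dots,H_m$ which centralize one another, then $\omega(d)\geq m$.
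\end{prop}

\begin{proof}
Every $K$-subalgebra of $D$ is a division algebra. Let $C_i$ be the one generated by $H_i$, let $Z_i$ be its center, and let $d_i>1$ be its degree over $Z_i$. Each $Z_i$ commutes with every $C_j$. Hence the $Z_i$ generate a field $L$ which commutes with every $C_j$, and $L$ is a global field.

The algebra $L\otimes_{Z_i}C_i$ is central simple of degree $d_i$ over $L$. So
\[
   C=(L\otimes_{Z_1}C_1)\otimes_L\dots\otimes_L(L\otimes_{Z_m}C_m)
\]
is central simple over $L$, and the multiplication map $C\to D$ is injective. Thus $C$ is a division algebra of degree $d_1\cdots d_m$. Its order in the Brauer group of $L$ divides the least common multiple of the $d_i$. By Proposition~\ref{prop:brauer}(3), the $d_i$ are therefore pairwise coprime. Finally, $D$ is a vector space over $C$, so $(d_1\cdots d_m)^2$ divides $d^2$.
\end{proof}

\begin{ex}
Theorem~\ref{thm:B}(1) does not extend to all torsion-free virtually special groups. Let $H$ be the fundamental group of the Klein bottle. It is non-abelian and has an abelian subgroup of index two, so a division algebra generated by a copy of $H$ has degree two over its center. The proof of Proposition~\ref{prop:obstruction} shows that $H\times H$ embeds in no division algebra over a global field. Theorem~\ref{thm:A} nevertheless applies to this group.
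\end{ex}

\section{Rational rotations}\label{sec:rotations}

We now prove Theorem~\ref{thm:A}. Fix a prime $p$, a graph $\Lambda$ satisfying \eqref{eq:nonempty}, and distinct primes $n_e\geq5$ for $e\in\cN$. Put $n=\prod_en_e$.

\subsection{Definite unitary groups}

The polynomial $X^2-X+p$ has two distinct roots modulo $p$, so $p$ splits in the imaginary quadratic field
\[
   E=\bQ\bigl(\sqrt{1-4p}\,\bigr).
\]
Fix a prime $\fp$ of $E$ above $p$, so that $E_\fp=\bQ_p$, and a second rational prime $p'\neq p$ which splits in $E$. By class field theory, there is a central division $E$-algebra $D_e$ of degree $n_e$ whose invariants are $1/n_e$ and $-1/n_e$ at the two places above $p'$, and zero elsewhere. It splits at $\fp$. Give it an involution as in Proposition~\ref{prop:albert}, and form the tensor products over $E$
\[
   D=\bigotimes_{e\in\cN}D_e,\qquad D_s=\bigotimes_{e\in\cN(s)}D_e .
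\]
By Proposition~\ref{prop:brauer}(1), $D$ is a division algebra of degree $n$. The tensor product of the involutions is an involution $x\mapsto x^*$ of $D$ which preserves each $D_s$. It becomes the conjugate transpose on $D\otimes_E\bC\cong M_n(\bC)$, and likewise on $D_s\otimes_E\bC$. As in \eqref{eq:identify}, with $k=E_\fp=\bQ_p$, we identify
\[
   D\otimes_EE_\fp=\End(V),\qquad D_s\otimes_EE_\fp=\End(W_s).
\]

Let $\mathbf H_s$ be the special unitary group of $D_s$. It is a connected semisimple group over $\bQ$ with
\[
   \mathbf H_s(\bQ)=\{g\in D_s: g^*g=1,\ \Nrd(g)=1\}.
\]
Its group of real points is a compact special unitary group, so $\mathbf H_s$ is anisotropic over $\bQ$. Since $p$ splits in $E$, the algebra $D_s\otimes_\bQ\bQ_p$ is a product of two factors exchanged by the involution. Projection to the factor at $\fp$ gives an isomorphism
\begin{equation}\label{eq:local-group}
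   \mathbf H_s(\bQ_p)\cong\SL(W_s),
\end{equation}
which on rational points is the inclusion $D_s\subset\End(W_s)$.

\subsection{The orthogonal representation}

The function $Q(x)=\trd(x^*x)$ is a positive definite quadratic form on the $2n^2$-dimensional $\bQ$-vector space $D$. If $g^*g=1$, then $Q(gx)=Q(x)$.

\begin{lem}\label{lem:squares}
The orthogonal sum of four copies of $Q$ is isometric over $\bQ$ to the sum of $8n^2$ squares.
\end{lem}

\begin{proof}
After diagonalizing $Q$, it suffices to treat the form $c(X_1^2+\dots+X_4^2)$ with $c$ a positive rational number. By Lagrange's theorem, $c$ is the norm of a Hamilton quaternion with rational coordinates. Multiplication by this quaternion is the required isometry.
\end{proof}

Put $M=8n^2$, and choose a $\bQ$-basis of $D^4$ which is orthonormal for this form. Left multiplication on $D^4$ gives an injective homomorphism of $\bQ$-algebras
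\[
   \lambda:D\longrightarrow \End_\bQ(\bQ^M)
\]
which sends elements with $g^*g=1$ to orthogonal matrices. Since $\mathbf H_s$ is connected, $\lambda$ embeds it in $\SO_M$.

\begin{prop}\label{prop:raag-rotations}
There are an injective homomorphism $\tau:A_\Lambda\to\SO_M(\bZ[1/p])$ and a constant $C$ such that the following hold, with $\nu$ taken at $p$.
\begin{enumerate}
\item For every $w\neq1$, the matrix $\tau(w)-1$ is invertible.
\item For every $w$, we have $-\nu(\tau(w))\geq|w|-C$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:lattice} and \eqref{eq:local-group}, the group
\[
   \Gamma_s=\{g\in\mathbf H_s(\bQ):\lambda(g)\in\SO_M(\bZ[1/p])\}
\]
is a lattice in $\SL(W_s)$. Propositions~\ref{prop:lattices} and~\ref{prop:criterion} give an injective homomorphism $\rho:A_\Lambda\to D^\times$ with $\rho(s)\in\Gamma_s$ and $\nu(\rho(w))=-\ell|w|$ in $\End(V)$. Put $\tau=\lambda\circ\rho$. This is injective and takes values in $\SO_M(\bZ[1/p])$.

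If $w\neq1$, then $\rho(w)-1$ is a nonzero element of the division algebra $D$. It is therefore invertible, and so is its image $\tau(w)-1$. This proves (1).

Since $\lambda$ is injective and $\bQ$-linear, the entries of $x\in D$ as a matrix in $\End(V)$ are fixed $\bQ_p$-linear combinations of the entries of $\lambda(x)$. Hence $\nu(x)\geq\nu(\lambda(x))-C$ for a constant $C$ and all $x\neq0$. Taking $x=\rho(w)$ proves (2).
\end{proof}

\subsection{Finite extensions}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose a finite index subgroup $H\leq G$ and an embedding $H\leq A_\Lambda$, undistorted if possible. Replacing $H$ by its normal core, we may assume that $H$ is normal in $G$. Let $t_1=1,t_2,\dots,t_m$ be coset representatives, and let $\sigma_0$ be the representation of $G$ induced from $\tau|_H$. It is given by block permutation matrices with blocks in $\tau(H)$, so its values are orthogonal matrices over $\bZ[1/p]$. For $h\in H$,
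\begin{equation}\label{eq:induced}
   \sigma_0(h)=\tau(t_1^{-1}ht_1)\oplus\dots\oplus\tau(t_m^{-1}ht_m).
\end{equation}
Elements outside $H$ permute the blocks nontrivially, so $\sigma_0$ is injective. Put $\sigma=\sigma_0\oplus\sigma_0$ and $N=2mM$. Then $\sigma$ embeds $G$ in $\SO_N(\bZ[1/p])$.

Let $g\in G$ have infinite order. Then $g^m$ is a nontrivial element of $H$. By \eqref{eq:induced} and Proposition~\ref{prop:raag-rotations}(1), the matrix $\sigma(g^m)$ fixes no nonzero vector of $\bR^N$. Hence neither does $\sigma(g)$.

Finally, suppose that $H$ is undistorted in $A_\Lambda$. Every $g\in G$ has the form $ht_i$ with $h\in H$. So \eqref{eq:induced} and Proposition~\ref{prop:raag-rotations}(2) give constants $c>0$ and $C'$ with
\[
   -\nu(\sigma(g))\geq c\,|g|_G-C' .
\]
The group $\SO_N(\bZ[1/p])$ is finitely generated, being a cocompact lattice in the compactly generated group $\SO_N(\bQ_p)$. The function $-\nu$ is subadditive, so on this group it is at most a constant multiple of the word length. Hence the word length of $\sigma(g)$ is bounded below by an increasing affine function of $|g|_G$, and $\sigma(G)$ is undistorted.
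\end{proof}

\begin{rmk}
For a right-angled Artin group on $r$ generators, Proposition~\ref{prop:raag-rotations} gives a dimension at most $8n^2$, where $n$ is the product of the first $r(r+1)/2$ primes greater than $3$. The bound does not depend on $p$.
\end{rmk}

\end{document}
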